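\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[british]{babel}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{definition}[theo]{Definition}

\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bF}{\mathbb F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\la}{\lambda}
\newcommand{\s}{\sigma}
\newcommand{\bs}{\bar\sigma}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\ddb}{i\partial\bar\partial}
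\newcommand{\oN}{\overline N}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\NS}{NS}

\begin{document}

\title[Symplectic compactifications of instanton moduli]{Symplectic compactifications of instanton moduli spaces on hyperk\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The normalised components of the moduli space of irreducible instantons on a compact manifold $X$ with holonomy $\Sp_n$ are hyperk\"ahler manifolds, in general incomplete. We prove that, in every complex structure of the twistor family for which $X$ is projective, each of them is the complement of a subvariety of codimension at least two in a projective symplectic variety, and that its $L^2$ metric is a singular Ricci-flat K\"ahler metric on this variety. For vector bundles on a polarised $X$, the variety is the normalised Donaldson-Uhlenbeck compactification. The proof rests on a compactification theorem for hyperk\"ahler manifolds which are algebraic, in a suitable sense, in two non-opposite complex structures.
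\end{abstract}

\maketitle

\section{Introduction}

Since Mukai's discovery that moduli spaces of sheaves on a K3 surface inherit its holomorphic symplectic form \cite{Mu}, instantons have been a principal source of compact hyperk\"ahler (hk) geometry. The irreducible anti-self-dual connections on a K3 surface form an hk manifold for the $L^2$ metric. It is usually incomplete, because curvature can concentrate at points. Adding ideal connections yields the Donaldson-Uhlenbeck compactification, which Donaldson related to the metric completion \cite{Do} and Li to the projective moduli space of sheaves \cite{Li}. The symplectic form survives compactification. One thus obtains {\it symplectic varieties} in the sense of Beauville \cite{Bea2}, and from them O'Grady's exceptional hk manifold of complex dimension ten \cite{OG1,PR}.

The anti-self-duality equations have a natural analogue on hk manifolds of any dimension $4n$: an {\it instanton}, or hyperholomorphic connection, has curvature of type $(1,1)$ for the whole sphere of complex structures \cite{Wa,MS,V1}. Devchand, Pontecorvo and Spiro \cite{DPS} parametrised the local solutions by holomorphic prepotentials on harmonic space, and applied this description to local compactness under a smallness assumption on the curvature. Without that assumption, sequences of instantons develop bubbles and singularities along subvarieties \cite{Ti}. Over a polarised manifold, Greb, Sibley, Toma and Wentworth \cite{GSTW} assembled the limits into a compact complex space, and asked whether it is a metric completion of the moduli space.

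For a compact base, Verbitsky showed that the normalised moduli space of instantons is again an hk manifold \cite{V1,V2}, and proposed to obtain new compact hk manifolds from such spaces \cite{V3}. This programme has been revived by the theory of modular and atomic sheaves of O'Grady, Markman and Beckmann (reviewed in \cite{OG2,BMS}). In particular, Bottini \cite{Bot} and O'Grady \cite{OG3} found components of moduli spaces of bundles on hk fourfolds which give compact hk manifolds. Their results concern special bundles, whose degenerations can be described explicitly. Bottini observes that for other known families of bundles the compactifications appear to be out of reach.

The difficulty is the following. On a K3 surface the symplectic form is non-degenerate at every stable sheaf, by Serre duality. For $n\geq2$ its non-degeneracy comes from harmonic theory for the instanton, which is not available at a general sheaf in the boundary. Since the deformation theory is obstructed, one cannot estimate the size of the boundary by counting parameters either. The form might therefore degenerate along a boundary divisor, and a component might have positive Kodaira dimension.

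In this paper we show that this never happens. Let $X$ be any compact manifold with holonomy $\Sp_n$ and $N$ any normalised component of a moduli space of irreducible instantons on $X$. Fix a complex structure of the twistor family in which $X$ is projective; these always form a dense set. We prove that {\it $N$ is the complement of a subvariety of codimension at least two in a projective symplectic variety $\oN$, and its $L^2$ metric is a singular Ricci-flat K\"ahler metric on $\oN$} (Theorem \ref{main}). For vector bundles on a polarised $X$ we prove further that {\it $\oN$ is the normalised Donaldson-Uhlenbeck compactification of $N$} (Theorem \ref{uhl}). By a recent theorem of Guo, Song and Sturm \cite{GSS}, it follows that $\oN$ is the metric completion of $N$. Up to normalisation, this answers the question of \cite{GSTW} for instantons on such $X$. It also follows that $N$ has Kodaira dimension zero and that a finite cover of $\oN$ is a product of an abelian variety and of irreducible symplectic varieties. Thus {\it every} positive-dimensional family of stable projectively hyperholomorphic bundles on $X$ leads to a compact symplectic variety.

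Our proof of the first theorem does not analyse degenerating instantons. It uses the fact that $N$ is algebraic in more than one complex structure. In a first complex structure, the minimal model programme gives a compactification on which the K\"ahler class of $N$ remains K\"ahler. In a second one, the holomorphic volume form defines a cohomology class of $N$ with compact support. Such a class can be transplanted to the first compactification, where the Hodge-Riemann relations determine one of its Hodge components. This forces every boundary divisor to be contracted. The argument applies to abstract hk manifolds (Theorem \ref{criterion}).

The closest earlier compactification theorems are those of Sacc\`a \cite{Sa} and of Liu, Liu and Xu \cite{LLX}. They also use the minimal model programme, but start from a fibration whose fibres are controlled in codimension one. Our argument needs no fibration. We do not prove that $\oN$ is irreducible symplectic or has a symplectic resolution, and we do not construct a complex structure on it when $X$ is taken with a non-projective one.

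After collecting the results to be quoted in \S 2, we prove the abstract compactification theorem in \S 3. In \S 4 we verify its hypotheses for moduli spaces of instantons. The main theorems and their consequences are in \S 5.

\section{Preliminaries}

\subsection{Hyperk\"ahler manifolds and symplectic varieties}\label{basics}
Let $(N,g,I_1,I_2,I_3)$ be a connected hk manifold of real dimension $4m>0$. Metrics are positive definite, but need not be complete. Each $\la\in S^2$ determines a complex structure $I_\la=\sum\la_aI_a$, with K\"ahler form $\Om_\la$, and we write $N_\la=(N,I_\la)$. If $(\la,\la',\la'')$ is a positive orthonormal basis of $\bR^3$, then $\s_\la=\Om_{\la'}+i\Om_{\la''}$ is a holomorphic symplectic form on $N_\la$, determined by $\la$ up to a phase. We often omit wedge signs. Codimensions of analytic sets are complex.

Give the complex span of $\Om_1,\Om_2,\Om_3$ the bilinear form for which these are orthonormal. The lines $\bC\s_\mu$ are exactly the isotropic lines, and $\s_\mu^\perp$ is spanned by $\s_\mu$ and $\Om_\mu$. Parametrising the isotropic conic, we see that for $\mu\neq\pm\la$ there is $\zeta\in\bC^*$ with
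\begin{equation}\label{twistor}
\s_\la+2\zeta\Om_\la-\zeta^2\bs_\la\in\bC^*\s_\mu\ ,\qquad \Om_\la-\zeta\bs_\la\in\bC\s_\mu+\bC\Om_\mu\ .
\end{equation}
Put $c_m=4^m(m!)^2/(2m)!$.

\begin{lem}\label{linear}
The forms $\Om=\Om_\la$ and $\s=\s_\la$ satisfy
\begin{equation}\label{identities}
\begin{gathered}
(\s\bs)^m=c_m\Om^{2m}\ ,\qquad 2m\,\s^{m-1}\Om^2=\s^m\bs\ ,\\
2m\,(\s\bs)^{m-1}\Om=c_m\Om^{2m-1}\ .
\end{gathered}
\end{equation}
If $\kappa$ is any positive definite $(1,1)$-form and $\s$ any $(2,0)$-form on $\bC^{2m}$ such that $c_m\kappa^{2m}\geq t\,(\s\bs)^m$ with $t>0$, then
\begin{equation}\label{amgm}
2m\,(\s\bs)^{m-1}\kappa^2\geq t^{1/m}(\s\bs)^m\ .
\end{equation}
\end{lem}

\begin{proof}
In suitable coordinates $\kappa=\frac i2\sum dz_j\,d\bar z_j$ and $\s=\sum_{k=1}^m s_k\,dz_{2k-1}dz_{2k}$ with $s_k\geq0$. The hk case is $s_1=\dots=s_m=1$, and \eqref{identities} follows by expanding. In general, with $e=\prod s_k^2$, we have $(\s\bs)^m=c_me\,\kappa^{2m}$ and
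$$2m\,(\s\bs)^{m-1}\kappa^2=c_m\Big(\frac1m\sum_k\prod_{l\neq k}s_l^2\Big)\kappa^{2m}\geq c_m\,e^{1-1/m}\kappa^{2m}\ ,$$
by the inequality between the arithmetic and geometric means. Since $te\leq1$, this gives \eqref{amgm}.
\end{proof}

A normal variety is a {\it symplectic variety} if its regular part carries a holomorphic symplectic form which extends holomorphically to a resolution. It then has canonical singularities and trivial canonical bundle \cite{Bea2}. Suppose that it is projective of dimension $d$, with a K\"ahler form $\theta$. The {\it singular Ricci-flat K\"ahler metric} in $[\theta]$ is the unique positive current $\theta+\ddb\psi$, with $\psi$ bounded, whose $d$-th power is a constant multiple of the volume form defined by the symplectic form. It is a smooth K\"ahler metric on the regular part \cite{EGZ,Pa}.

\subsection{Positive currents and ample models}\label{currents}
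Let $Y$ be a projective manifold of dimension $d$ and $T=\theta+\ddb\psi$ a closed positive $(1,1)$-current, with $\theta$ smooth. Suppose that $T$ is a smooth K\"ahler form on a dense Zariski open set $N$. We shall use three facts.
\begin{itemize}
\item[(P1)] The class $[\theta]$ is big \cite{Bo2}.
\item[(P2)] For every bounded $\theta$-plurisubharmonic ($\theta$-psh) function $\varphi$, the powers $(\theta+\ddb\varphi)^k$ are closed positive currents in $[\theta]^k$ with no mass on proper analytic subsets \cite{BT}.
\item[(P3)] If $\theta\geq0$, if $T^d|_N$ has bounded density with respect to a volume form of $Y$, and if $\int_NT^d=\int_Y\theta^d$, then $\psi$ is bounded \cite[Thms.~A and B]{BEGZ}.
\end{itemize}
When $\theta\geq0$, we may apply (P2) to $\max(\psi,-k)$. These functions coincide with $\psi$ on open sets exhausting $N$. Hence, if $d$ is even and $\tau$ is a holomorphic $(d-2)$-form on $Y$, so that $\tau\bar\tau$ is a positive form,
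\begin{equation}\label{mass}
\int_N T^d\leq\int_Y\theta^d\ ,\qquad \int_N\tau\bar\tau\,T^2\leq\int_Y\tau\bar\tau\,\theta^2\ .
\end{equation}

We also need the following consequence of the minimal model programme.

\begin{theo}[\cite{BCHM,DH}]\label{mmp}
Let $Y$ be a projective manifold with an effective canonical divisor and let $\alpha\in H^{1,1}(Y,\bR)$ be big. For small $\varepsilon>0$ there are a projective manifold $W$, a normal projective variety $Z$ with a K\"ahler form $\theta$, birational morphisms $p:W\to Y$ and $f:W\to Z$, and an effective $f$-exceptional $\bR$-divisor $E$, such that
$$p^*\big(\alpha+\varepsilon^{-1}c_1(K_Y)\big)=f^*[\theta]+[E]\ .$$
\end{theo}

Indeed, on a modification of $Y$ the class $\alpha$ is the sum of a K\"ahler class and an effective $\bR$-divisor. So, for small $\varepsilon$, the class $\varepsilon\alpha$ is the boundary class of a generalised klt pair on $Y$. The main theorem of Das and Hacon \cite{DH} says that a $\bQ$-factorial projective generalised klt pair with big boundary class and pseudo-effective adjoint class has a good minimal model. Here the adjoint class is big, and $Z$ is its ample model. When $\alpha$ is the class of an $\bR$-divisor, \cite{BCHM} suffices.

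\subsection{Cohomology of the complement of a divisor}\label{hodge}
Let $Y$ be a projective manifold of even dimension $d$, let $D=\bigcup D_i$ be a simple normal crossing divisor and let $j:N\to Y$ be the inclusion of its complement. Coefficients are complex unless indicated.
\begin{itemize}
\item[(H1)] The smooth forms on $Y$ whose pull-backs to all $D_i$ vanish compute $H_c^*(N)=H^*(Y,D)$. Extension by zero, $j_*:H^*_c(N)\to H^*(Y)$, satisfies $j_*(x\cdot j^*y)=j_*x\cdot y$, and $j^*j_*$ is the natural map $H^*_c(N)\to H^*(N)$.
\item[(H2)] The kernel of $j^*$ is the sum of the images of the Gysin maps of the $D_i$ \cite[8.2.8]{De}. Thus $\cK=\ker j^*\cap H^d(Y)$ is a Hodge substructure with $\cK^{d,0}=0$. Its annihilator $\cK^\perp\subset H^d(Y)$ is the Hodge substructure of classes restricting to zero on all $D_i$, and contains $j_*H^d_c(N)$.
\item[(H3)] The Hermitian form $Q(x,y)=\int_Yx\bar y$ on $H^{d-1,1}(Y)$ is non-degenerate, with exactly $h^{d-2,0}(Y)$ positive eigenvalues.
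\end{itemize}
The last statement is a case of the Hodge-Riemann relations: for a K\"ahler class $\kappa$, the form $Q$ is positive on $\kappa\cdot H^{d-2,0}(Y)$ and negative on the primitive classes.

\section{Hyperk\"ahler manifolds with two tame complex structures}

In this section $N$ is an hk manifold of real dimension $4m>0$ and $d=2m$.

\subsection{Tame complex structures}
\begin{definition}
A point $\la\in S^2$ is {\it tame} for $N$ if $N_\la$ is a dense Zariski open subset of a projective manifold, to which $\s_\la$ extends as a holomorphic form and $\Om_\la$ extends as a closed positive $(1,1)$-current.
\end{definition}

Both extensions can be pulled back by modifications, so we may always take the boundary to be a simple normal crossing divisor. The extension of $\s_\la$ is allowed to degenerate along it. Our aim is the following

\begin{theo}\label{criterion}
Suppose that $\la$ and $\mu\neq\pm\la$ are tame for $N$. Then $N_\la$ is a Zariski open subset of a projective symplectic variety $\oN$ such that:
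\begin{itemize}
\item[i)] $\oN\setminus N$ has codimension at least two;
\item[ii)] the symplectic form of $\oN$ restricts to $\s_\la$;
\item[iii)] $\Om_\la$ is the restriction of the singular Ricci-flat K\"ahler metric in a K\"ahler class of $\oN$.
\end{itemize}
\end{theo}

\begin{rem}
One tame structure is not enough. Take a double cover of a projective K3 surface, branched along a smooth ample curve. Remove the ramification curve and pull back an hk metric. The given complex structure is tame, but the surface is of general type.
\end{rem}

From now on we write $\Om=\Om_\la$ and $\s=\s_\la$. We first construct the variety $\oN$, using only the tameness of $\la$.

\begin{prop}\label{model}
The variety $N_\la$ is a Zariski open subset of a normal projective variety $\oN$, which carries a K\"ahler form $\theta$ and a $\theta$-psh function $\psi$ with $\Om=\theta+\ddb\psi$ on $N$.
\end{prop}

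\begin{proof}
Let $Y_0$ be a compactification as in the definition and $T_0$ the extension of $\Om$. The zero divisor $K$ of $\s^m$ is an effective canonical divisor, disjoint from $N$, and $[T_0]$ is big by (P1). Apply Theorem \ref{mmp} and put $\oN=Z$. There is an integrable function $\varphi$ on $W$ with
\begin{equation}\label{onW}
p^*\big(T_0+\varepsilon^{-1}[K]\big)-[E]=f^*\theta+\ddb\varphi\ ,
\end{equation}
where brackets now denote currents of integration. The map $f$ is an isomorphism over the complement of a set of codimension at least two, and there $\varphi$ defines a $\theta$-psh function. By normality it extends to a $\theta$-psh function $\psi$ on $\oN$. Since $\varphi=\psi\circ f$ almost everywhere, the current \eqref{onW} is positive. On $U=p^{-1}(N)$ it equals $p^*\Om-[E]$. Hence $E$ does not meet $U$, the function $\psi\circ f$ is smooth on $U$, and
\begin{equation}\label{onU}
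p^*\Om=f^*\theta+\ddb(\psi\circ f)\quad\text{on }U\ .
\end{equation}

Let $C\subset W$ be an irreducible curve meeting $U$. If $p(C)$ is a point, then $C\subset U$ and \eqref{onU} gives $\int_Cf^*\theta=0$, so $f(C)$ is a point. If $f(C)$ is a point, then \eqref{onU} shows that $p^*\Om$ vanishes on $C\cap U$, so $p(C)$ is a point. The fibres of $p$ and $f$ are connected and projective, hence connected by chains of curves. The two fibres through any point of $U$ therefore coincide. Thus $f\circ p^{-1}:N_\la\to\oN$ is an injective birational morphism. It is an open immersion by Zariski's Main Theorem.
\end{proof}

Fix a projective resolution $Y\to\oN$, which is an isomorphism over $N$ and for which $D=Y\setminus N=\bigcup D_i$ is a simple normal crossing divisor. We keep the symbols $\theta$, $\psi$ for the pull-backs to $Y$ and put
$$\alpha=[\theta]\in H^{1,1}(Y,\bR)\ ,\qquad T=\theta+\ddb\psi\ .$$
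As $Y$ is birational to $Y_0$, the form $\s$ is holomorphic on $Y$. We identify holomorphic forms on $Y$ with their cohomology classes.

\subsection{A class with compact support}
The second complex structure enters only through the next proposition.

\begin{prop}\label{key}
The class $\s^{m-1}\alpha$ restricts to zero on every $D_i$, and
\begin{equation}\label{relation}
2m\,\s^{m-1}\alpha^2=\s^m\bs\quad\text{in }H^{d,2}(Y)\ .
\end{equation}
\end{prop}

\begin{proof}
Choose $\zeta$ as in \eqref{twistor} and put $\s'=\s+2\zeta\Om-\zeta^2\bs$, a constant multiple of $\s_\mu$. Let $(Y',D')$ be a normal crossing compactification of $N_\mu$ given by the tameness of $\mu$. The form $\s'^m$ is holomorphic of top degree on $Y'$, so its pull-back to each component of $D'$ vanishes. By (H1) it defines a class
$$\Pi\in H^d_c(N)\ ,$$
whose image in $H^d(N)$ is $[\s']^m$. The class $[\Om_\mu]\in H^2(N)$ is represented by a smooth closed $(1,1)$-form $\eta$ on $Y'$. For reasons of type, the products of $\s'^m$ with $\s'$ and with $\eta$ vanish identically on $Y'$. By \eqref{twistor} we obtain
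$$\Pi\cdot[\Om-\zeta\bs]=0\quad\text{in }H^{d+2}_c(N)\ .$$

These properties of $\Pi$ refer only to the manifold $N$. We may therefore pass to the other compactification $j:N\to Y$. By (H1) and (H2), the class $R=j_*\Pi\in H^d(Y)$ satisfies
\begin{equation}\label{three}
R\in\cK^\perp\ ,\quad R-(\s+2\zeta\alpha-\zeta^2\bs)^m\in\cK\ ,\quad R\cdot(\alpha-\zeta\bs)=0\ .
\end{equation}
Decompose $R$ into Hodge types on $Y$ and put $\beta=R^{d-1,1}/(2m\zeta)$ and $\tau_0=\s^{m-1}$. Since $\cK^{d,0}=0$, we have $R^{d,0}=\s^m$. Taking the $(d-1,1)$-components of the first two relations in \eqref{three} and the $(d,2)$-component of the third, we find
\begin{equation}\label{beta}
\beta\in\cK^\perp\ ,\qquad \beta-\tau_0\alpha\in\cK\ ,\qquad 2m\,\beta\alpha=\s^m\bs\ .
\end{equation}
It suffices to show that $\beta=\tau_0\alpha$.

On $H^{d-2,0}(Y)$ consider the Hermitian forms
$$h(\tau,\tau')=Q(\tau\alpha,\tau'\alpha)=\int_Y\tau\bar\tau'\theta^2\ ,\qquad h_0(\tau,\tau')=\int_N\tau\bar\tau'\Om^2\ .$$
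By \eqref{mass}, $h_0$ is finite and $h\geq h_0$. Since $\Om$ is a K\"ahler form, $h_0$ is positive definite. So $Q$ is positive definite on $\alpha\cdot H^{d-2,0}(Y)$, a space of dimension $h^{d-2,0}(Y)$. By (H3), $Q$ is negative definite on its orthogonal complement. Write
$$\beta=\tau_1\alpha+\gamma$$
with $\gamma$ in this complement. The last relation in \eqref{beta} and the second identity in \eqref{identities} give, for every $\tau$,
\begin{equation}\label{first}
h(\tau_1,\tau)=Q(\beta,\tau\alpha)=\frac1{2m}\int_N\s^m\bs\,\bar\tau=h_0(\tau_0,\tau)\ .
\end{equation}
The first two relations in \eqref{beta} give $Q(\beta,\beta)=Q(\beta,\tau_0\alpha)$, that is,
\begin{equation}\label{second}
h(\tau_1,\tau_1)+Q(\gamma,\gamma)=h_0(\tau_0,\tau_0)\ .
\end{equation}
Using \eqref{second} and \eqref{first} with $\tau=\tau_1$, we get
$$h_0(\tau_0-\tau_1,\tau_0-\tau_1)=Q(\gamma,\gamma)-(h-h_0)(\tau_1,\tau_1)\ .$$
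The left-hand side is non-negative and both terms on the right are non-positive. Hence all three vanish, so that $\tau_1=\tau_0$ and $\gamma=0$.
\end{proof}

\subsection{Boundedness of the potential}
Proposition \ref{key} says nothing directly about a divisor $D_i$ on which $\s^{m-1}$ vanishes. To reach such divisors we first show that no volume is lost at the boundary.

\begin{prop}\label{bounded}
We have $\int_Y\alpha^d=\int_N\Om^d$, and $\psi$ is bounded.
\end{prop}

\begin{proof}
The smooth semipositive form $\nu=(\s\bs)^m/c_m$ on $Y$ equals $\Om^d$ on $N$. Put $v=\int_Y\nu$ and fix a K\"ahler form $\kappa_0$ on $Y$. For $\delta>0$, Yau's theorem \cite{Ya} gives a K\"ahler form $\kappa_\delta\in\alpha+\delta[\kappa_0]$ with
$$\kappa_\delta^d=t_\delta(\nu+\delta\kappa_0^d)\ ,$$
where the constants $t_\delta$ tend to $t=v^{-1}\int_Y\alpha^d$ as $\delta\to0$. Integrate \eqref{amgm} for $\kappa_\delta$ and let $\delta\to0$. This gives
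$$2m\int_Y(\s\bs)^{m-1}\alpha^2\geq t^{1/m}\int_Y(\s\bs)^m\ .$$
By \eqref{relation}, the left-hand side equals $\int_Y(\s\bs)^m$. Hence $t\leq1$, while $t\geq1$ by \eqref{mass}. The boundedness of $\psi$ now follows from (P3).
\end{proof}

\subsection{Contraction of the boundary}
\begin{proof}[Proof of Theorem \ref{criterion}]
By Proposition \ref{bounded} and (P2), the closed currents $c_mT^{d-1}$ and $2m(\s\bs)^{m-1}T$ have no mass on $D$. They agree on $N$ by \eqref{identities}, and so they agree on $Y$. Passing to cohomology and using Proposition \ref{key},
$$c_m\int_{D_i}\alpha^{d-1}=2m\int_{D_i}\bs^{m-1}\cdot\s^{m-1}\alpha=0\ .$$
Since $\alpha$ is the pull-back of a K\"ahler class of $\oN$, the image of every $D_i$ has dimension less than $d-1$. This proves (i).

Consequently $\s$ extends to the regular part of $\oN$. It is non-degenerate there, for otherwise $\s^m$ would vanish on a divisor disjoint from $N$. It also extends to the resolution $Y$. So $\oN$ is a symplectic variety and (ii) holds. Finally, $\psi$ is bounded and $c_mT^d=(\s\bs)^m$, which is (iii).
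\end{proof}

\section{Moduli spaces of instantons on hk manifolds}

In the remainder of the paper $X$ is a compact hk manifold of dimension $4n$ with holonomy $\Sp_n$. Its K\"ahler and symplectic forms are denoted by $\om_\la$ and $\s^X_\la$. Note that $*\om_\la=\om_\la^{2n-1}/(2n-1)!$ depends linearly on $\la$ and that $*\s^X_\la$ has type $(2n,2n-2)$ on $X_\la$, the Hodge operator being extended $\bC$-linearly.

We recall from \cite{Bea1,Hu} that $X$ is simply connected and that $H^2(X,\bQ)$ carries the Beauville-Bogomolov form $q$, of signature $(3,b_2-3)$. The classes $[\om_\la]$ span a positive three-space. For a K\"ahler class $\kappa$, the linear form $\xi\mapsto\int_X\xi\kappa^{2n-1}$ is a positive multiple of $q(\cdot,\kappa)$.

We call $\la$ {\it projective} if $X_\la$ is projective. {\it The projective points are dense in $S^2$.} Indeed, a rational class $\xi$ close to a given $[\om_{\la_0}]$ has $q(\xi,\xi)>0$, and its projection to the three-space is a multiple of some $[\om_\la]$ with $\la$ close to $\la_0$. Then $\xi$ has type $(1,1)$ on $X_\la$, which is projective by Huybrechts' criterion \cite{Hu}.

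\subsection{Instantons and the $L^2$ metric}\label{moduli}
Let $G$ be a compact connected Lie group with trivial centre and $P$ a principal $G$-bundle over $X$. Traces are taken in the adjoint representation, and the Lie algebra has the inner product $\langle\xi,\eta\rangle=-\tr(\xi\eta)$. A connection $A$ on $P$ is an {\it instanton} if $F_A$ has type $(1,1)$ for every $I_\la$. Then $\Lambda_\la F_A=0$ for all $\la$, so $A$ is Hermitian-Yang-Mills (HYM) on every $X_\la$. We call $A$ {\it irreducible} if its stabiliser in the gauge group is trivial. Let $\cB$ be the Hilbert manifold of gauge classes of irreducible connections, in a high Sobolev norm, and $\cM\subset\cB$ the set of instantons. We assume that $\cM\neq\emptyset$.

\begin{rem}\label{bundles}
The basic case is $G=\PU_r$. Let $E$ be a slope stable, possibly twisted, vector bundle on $(X_\la,\om_\la)$ whose discriminant $\Delta=2rc_2-(r-1)c_1^2$ has type $(2,2)$ for all the complex structures. Then its projectivisation carries an instanton \cite{V1}, which is irreducible because $X$ is simply connected. These are the stable {\it projectively hyperholomorphic} bundles. They include all slope stable atomic bundles \cite{Bec}.
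\end{rem}

For every connection and every $\la$ one has the energy identity
\begin{equation}\label{energy}
\|F_A\|^2=k_\la(P)+4\|F_A^{0,2}\|^2+\|\Lambda_\la F_A\|^2\ ,
\end{equation}
where types refer to $I_\la$ and $k_\la(P)$ is a characteristic number. As $P$ carries an instanton, for each $\la$ the HYM connections are the absolute minima of the energy. Hence a connection which is HYM for one $\la$ is an instanton. Likewise, taking the Hessian of \eqref{energy} at an instanton shows that
$$V_A=\{a\in\Omega^1(\ad P):\ d_A^*a=0\ ,\ \Lambda_\la d_Aa=0\ ,\ (d_Aa)^{0,2}=0\}\subset T_A\cB$$
does not depend on $\la$. The map $a\mapsto a^{0,1}$ identifies $V_A$ with the harmonic forms representing $H^1(X_\la,\ad P^\bC)$. So $V_A$ is invariant under the pointwise action of each $I_\la$ on $1$-forms, and is a quaternionic vector space.

We use the Kobayashi-Hitchin correspondence in the following form \cite{AB,LT}. A holomorphic $G^\bC$-bundle on a compact K\"ahler manifold admits an HYM connection if and only if it is polystable, and this holds if and only if its adjoint bundle is polystable. The connection is unique up to gauge equivalence, and the automorphism group of the bundle is the complexification of its stabiliser. In this way $\cM$ becomes a reduced complex space $\cM_\la$, the moduli space of stable $G^\bC$-bundles on $X_\la$ of topological type $P$ without non-trivial automorphisms. Its germ at $A$ is the reduced Kuranishi space in $V_A$. The inclusion of this germ into $\cB$ extends to a smooth map on a neighbourhood of $0\in V_A$, whose differential at $0$ is the inclusion $V_A\subset T_A\cB$. (One solves $\Lambda_\la F=0$ in the complex gauge orbits of the Kuranishi family by the implicit function theorem.)

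The next result is due to Verbitsky for vector bundles \cite{V1,V2}. We give the argument in order to cover all $G$.

\begin{prop}\label{smooth}
The normalisation of $\cM_\la$ is smooth and, as a manifold immersed in $\cB$, independent of $\la$. With the $L^2$ metric and the complex structures $I_\la$, each of its connected components is an hk manifold.
\end{prop}

\begin{proof}
Let $J$ be a complex structure of the family which anticommutes with $I_\la$. On the $(0,*)$-forms with values in a Hermitian bundle with an instanton connection, $\bar\partial$ and $J^{-1}\partial J$ are anticommuting differentials which satisfy the analogue of the $\partial\bar\partial$-lemma \cite{V1,MO}. For $\ad P^\bC$ both are derivations of the bracket. So the Dolbeault Lie algebra is formal, and the Kuranishi germ is isomorphic to a quadratic cone \cite{GM}. In particular, the germ of $\cM_\la$ at $A$ is isomorphic to its reduced tangent cone $C\subset V_A$.

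As a set, $C$ is the tangent cone of the subset $\cM$ of $\cB$. It is therefore independent of $\la$ and complex analytic for every $I_\la$. At a general point of $C$, the second fundamental form $S$ is complex bilinear for $I_1$ and $I_2$. Then $I_1I_2S(x,y)=S(I_1x,I_2y)=I_2I_1S(x,y)$, so $S=0$. Hence $C$ is a finite union of quaternionic subspaces.

It follows that the local branches of $\cM_\la$ are submanifolds of $\cB$ with quaternionic tangent spaces. They do not depend on $\la$, being the closures of the local connected components of the set of points where $\cM$ is a submanifold. Finally, on a branch the K\"ahler forms are
\begin{equation}\label{Omega}
\Om_\la(a,b)=\int_X\langle a\wedge b\rangle\wedge*\om_\la\ .
\end{equation}
By Stokes' theorem, this expression is unchanged if terms $d_A\xi$ are added to $a,b\in V_A$. So $\Om_\la$ is locally the pull-back of a constant form on the affine space of connections, and is closed.
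\end{proof}

\begin{definition}
An {\it instanton component} on $X$ is a connected component $N$ of positive dimension of the normalisation of $\cM$, for some $G$ and $P$.
\end{definition}

Let $f:U\to N$ be a smooth map. Consider a $G$-bundle on $X\times U$ with any connection which restricts to the instanton $f(u)$ on each $X\times\{u\}$, and let $\bF$ be its curvature. Then
\begin{equation}\label{fibre}
f^*\Om_\la=\frac12\int_X\tr(\bF\wedge\bF)\wedge*\om_\la\qquad\text{for all }\la\ .
\end{equation}
In fact, the components of $\bF$ along $U$ do not contribute, because $F_A\wedge*\om_\la=0$. The mixed components represent $df$ up to terms $d_A\xi$, and give \eqref{Omega}.

\subsection{Quasi-projectivity}
Even for projective $\la$, the class $[\om_\la]$ is in general transcendental. We replace it by a polarisation, following the chamber argument of Greb and Toma \cite{GT}.

\begin{prop}\label{qp}
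If $\la$ is projective, then $\cM_\la$ is quasi-projective and there is an algebraic universal $G^\bC$-bundle on $X_\la\times\cM_\la$.
\end{prop}

\begin{proof}
Let $\ell$ be the $q$-orthogonal projection of $[\om_\la]$ to $\NS(X_\la)_\bR$. It lies in the positive cone and has the same degree as $[\om_\la]$ on every curve. So it is a K\"ahler class by \cite{Bo1}. The degrees of a sheaf with respect to $\ell$ and $[\om_\la]$ have the same sign, namely that of $q(c_1,\ell)$.

Choose a simplex $\Theta\subset\NS(X_\la)_\bR$ with rational ample vertices $H_i$, containing $\ell$ in its interior. Consider the vector bundles of the topological type of $\ad P^\bC$ which are slope semistable for some class in $\Theta$. They have rational first Chern class zero. They form a bounded family, since $\Theta$ is a compact subset of the K\"ahler cone of a projective manifold \cite[\S 6]{GT}. By Grothendieck's lemma \cite[1.7.9]{HL}, their saturated subsheaves of non-negative degree for some $H_i$ have first Chern classes in a finite set $\Xi$. All their other saturated subsheaves have negative degree for every class in $\Theta$.

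The classes of $\Xi$ orthogonal to $\ell$ cut out a rational subspace containing $\ell$. Choose a rational class $H\in\Theta$ in this subspace, so close to $\ell$ that $q(\xi,H)$ and $q(\xi,\ell)$ have the same sign for all $\xi\in\Xi$. For every saturated subsheaf of a bundle in the family, the degrees for $H$ and $[\om_\la]$ then have the same sign. Hence a bundle of this topological type is polystable for $H$ if and only if it is polystable for $[\om_\la]$.

It follows that $\cM_\la$ is the reduced moduli space of $G^\bC$-bundles of type $P$ which are slope stable for $H$ and have no non-trivial automorphisms. These form a Zariski open subset of the stable locus in the projective moduli space of G\'omez and Sols \cite{GS}. As there are no automorphisms, the family on the parameter scheme descends to a universal bundle.
\end{proof}

In particular, $N_\la$ is a smooth quasi-projective variety. We denote by $\cV$ the adjoint bundle of the universal bundle, pulled back to $X_\la\times N_\la$. The HYM reductions to $G$ on the slices are unique and depend smoothly on the parameter, by the implicit function theorem. They give a Hermitian metric $h_1$ on $\cV$, whose curvature $\bF_1$ may be used in \eqref{fibre}.

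\subsection{Extension of the symplectic and K\"ahler forms}
The construction of holomorphic $2$-forms from a universal sheaf is classical \cite[Ch.~10]{HL}. For vector bundles on polarised manifolds, the extension of the K\"ahler form as a current is due to Biswas and Schumacher \cite{BS}. We need the following version, which also identifies a cohomology class.

\begin{lem}\label{extension}
Let $\la$ be projective, $Y$ a connected projective manifold, $U\subset Y$ a dense Zariski open set and $f:U\to N_\la$ a morphism. Then $f^*\s_\la$ extends to a holomorphic form on $Y$, and $f^*\Om_\la$ extends to a closed positive current $T$.

If $f^*\cV$ has a coherent extension $\cW$ to $X_\la\times Y$ which is locally free outside a set of codimension at least three, then $T$ can be chosen in the class
$$-4\pi^2\pr_{Y*}\big(\ch_2(\cW)\cdot[*\om_\la]\big)\ .$$
\end{lem}

\begin{proof}
Take any coherent extension $\cW$. There is a birational morphism $\pi:Z\to X_\la\times Y$ from a projective manifold, which is an isomorphism over the locally free locus of $\cW$, such that $\cW'=\pi^*\cW/\text{torsion}$ is locally free. Let $\rho:Z\to Y$ be the projection. Choose a smooth metric $h_0$ on $\cW'$, with curvature $\bF_0$, and define closed currents on $Y$ by
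$$S_0=\tfrac12\rho_*\big(\tr\bF_0^2\wedge*\s^X_\la\big)\ ,\qquad T_0=\tfrac12\rho_*\big(\tr\bF_0^2\wedge*\om_\la\big)\ .$$
They have types $(2,0)$ and $(1,1)$. In particular, $S_0$ is a holomorphic form.

Over $X\times U$ write the pull-back of $h_1$ as $h_0e^s$, and let $\bF_t$ be the curvature of $h_t=h_0e^{ts}$. The Bott-Chern formula reads
\begin{equation}\label{BC}
\tr\bF_1^2-\tr\bF_0^2=2\,\ddb\chi\ ,\qquad \chi=\int_0^1\tr(s\,i\bF_t)\,dt\ .
\end{equation}
Since $\chi$ has type $(1,1)$, the integral of $\chi\wedge*\s^X_\la$ over $X$ vanishes. So \eqref{fibre} and \eqref{BC} give $f^*\s_\la=S_0$ on $U$. They also give
$$f^*\Om_\la=T_0+\ddb\varphi\quad\text{on }U\ ,\qquad\varphi=\int_X\chi\wedge*\om_\la\ .$$
The function $\varphi$ is Donaldson's functional, and $\varphi\leq0$. Indeed, on each slice the function $t\mapsto\int_X\tr(s\,i\bF_t)\wedge*\om_\la$ vanishes at $t=1$, by the HYM equation, and its derivative is a positive multiple of $\|\bar\partial s\|^2_{h_t}$.

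Let $\kappa$ be a K\"ahler form on $Z$, so large that $\frac12\tr\bF_0^2+\kappa^2$ is strongly positive. The closed currents $T_-=\rho_*(\kappa^2\wedge*\om_\la)$ and $T_+=T_0+T_-$ are positive. They have no mass on $Y\setminus U$, whose preimage in $Z$ has measure zero. If $u$ is a local potential of $T_+$, then on $U$
$$\ddb(u+\varphi)=f^*\Om_\la+T_-\geq0\ .$$
Being locally bounded above on $Y$, the function $u+\varphi$ extends as a psh function across $Y\setminus U$. Thus $\varphi$ is integrable and $T_++\ddb\varphi\geq0$ on $Y$. Since $T_-$ has no mass outside $U$, the current $T=T_0+\ddb\varphi$ is positive as well. It extends $f^*\Om_\la$.

The class of $T$ is $-4\pi^2\pr_{Y*}(\pi_*\ch_2(\cW')\cdot[*\om_\la])$. The classes $\pi_*\ch_2(\cW')$ and $\ch_2(\cW)$ agree on the locally free locus. Restriction to the complement of an analytic set of codimension at least three is injective on $H^4$, so the last assertion follows.
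\end{proof}

\section{Compactification and completion theorems}

\subsection{The symplectic compactification}
\begin{theo}\label{main}
Let $X$ be a compact hk manifold with holonomy $\Sp_n$, let $N$ be an instanton component on $X$ and let $\la$ be projective. Then $N_\la$ is a Zariski open subset of a projective symplectic variety $\oN_\la$, with complement of codimension at least two. The symplectic form of $\oN_\la$ extends $\s_\la$, and the $L^2$ metric is the restriction of the singular Ricci-flat K\"ahler metric in a K\"ahler class of $\oN_\la$.
\end{theo}

\begin{proof}
By Proposition \ref{qp}, and by Lemma \ref{extension} applied to the identity map, every projective point of $S^2$ is tame for $N$. The projective points are dense, so there is one different from $\pm\la$. Theorem \ref{criterion} now applies.
\end{proof}

By the construction in Proposition \ref{model}, the inclusion $N_\la\subset\oN_\la$ respects the algebraic structure of the moduli space.

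\subsection{The Donaldson-Uhlenbeck compactification}
Suppose now that $[\om_\la]=H$ is a very ample class; by rescaling, this covers all rational K\"ahler classes. Suppose also that $P$ is the $\PU_r$-bundle of a Hermitian vector bundle $E$ with $c_1(E)$ of type $(1,1)$. As $X$ is simply connected, $\cM_\la$ is the reduced moduli space of slope stable holomorphic structures on $E$. We recall two of its compactifications.

Greb and Toma \cite{GT} constructed a projective variety $M^{\mu ss}$, containing the weak normalisation of $\cM_\la$ as a Zariski open set. Each flat family $\cE$ of slope semistable torsion-free sheaves with the invariants of $E$, over a smooth base $B$, has a classifying morphism $B\to M^{\mu ss}$. Under it, a fixed ample line bundle pulls back to a fixed power of the determinant line bundle associated with the class $-r[\cO_C]+\chi(E|_C)[\cO_x]$. Here $x$ is a point and $C$ is a complete intersection curve of class $H^{2n-1}$. Since $H^1(X)=0$, the Grothendieck-Riemann-Roch formula shows that this determinant bundle has first Chern class $\frac12\pr_{B*}(\Delta(\cE)H^{2n-1})$. So there is a real ample class $a$ on $M^{\mu ss}$ with
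\begin{equation}\label{determinant}
a|_B=4\pi^2\pr_{B*}\big(\Delta(\cE)\cdot[*\om_\la]\big)
\end{equation}
for all such families.

The Donaldson-Uhlenbeck compactification $\overline\cM_{\mathrm{DU}}$ consists of the limits of sequences in $\cM$. A limit is a pair formed by a singular HYM connection and a bubbling cycle of codimension two. By \cite[Thm.~1.2]{GSTW}, it is a compact complex space, and there is a finite surjective holomorphic map onto it from the closure of $\cM_\la$ in $M^{\mu ss}$, extending the identity. Thus the closures of the image of $N$ in the two spaces have the same normalisation. We denote it by $N_{\mathrm{DU}}$.

\begin{theo}\label{uhl}
The identity of $N$ extends to an isomorphism $\oN_\la\simeq N_{\mathrm{DU}}$. In particular, the normalisation of every positive-dimensional irreducible component of $\overline\cM_{\mathrm{DU}}$ is a projective symplectic variety, in which the ideal and reducible instantons have codimension at least two.
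\end{theo}

\begin{proof}
Choose a projective manifold $W\supset N$ with birational morphisms $f:W\to\oN_\la$ and $f':W\to N_{\mathrm{DU}}$, both isomorphisms over $N$. Let $\alpha=f^*[\theta]$, where $[\theta]$ is the K\"ahler class of Theorem \ref{main}, and let $\alpha'$ be the pull-back of $a$. A curve is contracted by $f$ if and only if $\alpha$ has degree zero on it, and the same holds for $f'$ and $\alpha'$. As both targets are normal, it suffices to show that $\alpha=\alpha'$.

Restrict the universal projective bundle to $\{x\}\times N$ and let $N'\to N$ be its total space. Over $X\times N'$ there is a universal vector bundle $\cE$, and $\ch_2(\cV)$ pulls back to $-\Delta(\cE)$. By \eqref{fibre} and \eqref{determinant}, the classes $\alpha$ and $\alpha'$ agree on $N'$, and hence on $N$. So $\alpha'-\alpha=[\Gamma]$ for an $\bR$-divisor $\Gamma$ supported on $W\setminus N$. By Theorem \ref{main}, $\Gamma$ is $f$-exceptional. It is also $f$-nef, because $\alpha'$ is nef. The negativity lemma \cite[3.39]{KM} gives $\Gamma\leq0$.

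Let $B\subset W$ be a smooth curve, cut out by general very ample divisors, and put $B^o=B\cap N$. By Tsen's theorem there is a universal vector bundle on $X\times B^o$. By Langton's theorem \cite{La}, it extends to a flat family $\cE$ of slope semistable torsion-free sheaves over $B$. Each of the finitely many added fibres is locally free outside codimension two, so $\cE$ is locally free outside codimension three in $X\times B$. Apply Lemma \ref{extension} to the sheaf of trace-free endomorphisms of $\cE$. Together with \eqref{determinant}, it gives
$$\alpha'\cdot B\geq\int_{B^o}\Om_\la=\alpha\cdot B\ ,$$
where the equality holds because the potential $\psi$ is bounded. Thus $\Gamma\cdot B\geq0$. Since $B$ meets every non-zero effective divisor positively and $\Gamma\leq0$, we conclude that $\Gamma=0$.
\end{proof}

\subsection{The metric completion}
Guo, Song and Sturm \cite[Cor.~1.2]{GSS} have proved that, for a singular K\"ahler-Einstein metric on a compact normal K\"ahler space with klt singularities, the metric completion of the regular part is homeomorphic to the space itself. Their theorem is used only in the next statement.

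\begin{cor}
For every compact manifold with holonomy $\Sp_n$, the completion of any instanton component $N$ in the $L^2$ Riemannian distance is compact. It is homeomorphic to $\oN_\la$ for every projective $\la$ and, in the setting of Theorem \ref{uhl}, to $N_{\mathrm{DU}}$.
\end{cor}

\begin{proof}
By Theorem \ref{main}, the quoted result applies to $\oN_\la$. Removing a proper analytic subset from a K\"ahler manifold does not change distances. So $N$ and the regular part of $\oN_\la$ have the same completion.
\end{proof}

\subsection{The structure of instanton components}
\begin{cor}
Let $N$ be an instanton component and let $\la$ be projective.
\begin{itemize}
\item[i)] Every smooth projective model of $N_\la$ has Kodaira dimension zero.
\item[ii)] Every finite subset of $N_\la$ lies on a complete irreducible curve contained in $N_\la$.
\item[iii)] A finite \'etale cover of $N_\la$ is the complement of a subvariety of codimension at least two in a product of an abelian variety and of irreducible symplectic varieties. Factors of either kind may be absent.
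\end{itemize}
\end{cor}

\begin{proof}
The variety $\oN_\la$ has canonical singularities and trivial canonical bundle, whence (i). A general complete intersection curve of high degree through the given points misses the boundary, whence (ii). By the singular decomposition theorem \cite{HP}, $\oN_\la$ has a finite cover, \'etale in codimension one, which is a product of an abelian variety, irreducible symplectic varieties and Calabi-Yau varieties of dimension at least three. The last kind carry no holomorphic $1$- or $2$-forms on their regular parts, so they cannot occur in a symplectic product. The cover is \'etale over $N$ by purity of the branch locus.
\end{proof}

We conclude with a restriction on the number of moduli. Call the metric of $X$ {\it generic} if no non-zero class in $H^2(X,\bQ)$ is $q$-orthogonal to all the $[\om_\la]$. This holds for a very general K\"ahler class on a given complex manifold $X_\la$.

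\begin{cor}
If $N$ has real dimension four and $\la$ is projective, then $N_\la$ is the complement of a finite set in an abelian surface or in a K3 surface with rational double points. If $b_2(X)\geq23$ and the metric is generic, then every instanton component has real dimension at least eight. The bound on $b_2$ holds for $X$ of type $K3^{[n]}$, $n\geq2$, or OG10.
\end{cor}

\begin{proof}
A projective symplectic surface has rational double points, and its minimal resolution is an abelian or a K3 surface. This gives the first claim. The manifold $N$ is obtained from the resolution by removing points and trees of rational curves, so $b_2(N)\leq22$.

It remains to show that $b_2(N)\geq b_2(X)$ for a generic metric. Identify $H^2(X,\bQ)$ with $H^{4n-2}(X,\bQ)$ by means of $q$ and Poincar\'e duality, and consider
$$\Psi:H^2(X,\bQ)\to H^2(N,\bQ)\ ,\qquad \Psi(\xi)=\pr_{N*}\big(\ch_2(\cV)\cdot\xi\big)\ .$$
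This map does not depend on $\la$. For projective $\la$ it is a morphism of mixed Hodge structures, so its kernel is a Hodge substructure. By \eqref{fibre}, it sends $[\s^X_\la]$ to a non-zero multiple of $[\s_\la]$, which is non-zero by Lemma \ref{extension} and (H2). So every class in the kernel has type $(1,1)$ for all projective $\la$. Such a class is orthogonal to all the $[\om_\la]$, and therefore vanishes.
\end{proof}

\end{document}
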